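\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\sumk}{\sideset{}{^\kappa}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\bar}{\overline}

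\begin{document}
\title[Twists of two cusp forms on $\GL_3$]{Central values of twists of two cusp forms on $\GL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1$ and $\pi_2$ be cuspidal automorphic representations of $\GL_3(\A_\QQ)$. The average of
$$
L(\tfrac12+it,\pi_1\times\chi)\bar{L(\tfrac12+it,\pi_2\times\chi)}
$$
over primitive Dirichlet characters $\chi$ of conductor about $Q$ has previously been evaluated only after a further average over $t$. In this paper we evaluate it at $t=0$, unconditionally and with no restriction on ramification. In particular we obtain the second moment of the central values of the twists of a cusp form on $\GL_3$. We deduce that there are infinitely many $\chi$ for which $L(\tfrac12,\pi_1\times\chi)$ and $L(\tfrac12,\pi_2\times\chi)$ are both nonzero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

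Let $\pi_1$ and $\pi_2$ be cuspidal automorphic representations of $\GL_3(\A_\QQ)$ whose central characters are trivial on $\RR_{>0}$. Consider the products
\begin{align}\label{prod}
L(\tfrac12,\pi_1\times\chi)\bar{L(\tfrac12,\pi_2\times\chi)}
\end{align}
as $\chi$ runs over the primitive Dirichlet characters of conductor about $Q$. One would like to compute their mean value, and to know that they are not almost all zero.

Luo \cite{Luo} proved that each factor of \eqref{prod} is nonzero infinitely often, by computing a first moment over factorable moduli. Blomer and Li \cite{BL} computed that moment over all moduli, and Radziwi\l\l{} and Yang \cite{RY} extended Luo's theorem to $\GL_4$. Simultaneous nonvanishing for $\GL_3$ and $\GL_1$ is due to Li, Li and Lin \cite{LLL} and to Ghosh and Mitra \cite{GM}. For two cusp forms on $\GL_3$, Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} found the mean value of \eqref{prod} with $\tfrac12$ replaced by $\tfrac12+it$ and $t$ averaged over an interval of length at least $Q^\varepsilon$. When $\pi_1\not\cong\pi_2$ they also assume equal conductors and a fourth moment bound for the coefficients. Their theorem is a cuspidal analogue of the sixth moment of Conrey, Iwaniec and Soundararajan \cite{CIS2}.

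An average over $t$ gives no information at the central point. So far it has been removed only when one of the two $L$-functions factors. Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR} did this for $\pi_1=\pi_2=1\boxplus1\boxplus1$, and Chen and Lin \cite{CL} for $\pi_1=\pi_2=1\boxplus f$ under Selberg's eigenvalue conjecture. The closest result is that of Sharma \cite{Sh}, who treats $\pi_1$ cuspidal and $\pi_2=1\boxplus f$, both of level one, for moduli with a small prime factor. In the hardest range the arguments of \cite{CLMR} and \cite{Sh} open a Dirichlet convolution. This is impossible when $\pi_1$ and $\pi_2$ are both cuspidal.

In this paper we settle the cuspidal case.

\subsection{Statement of the asymptotic formula}\label{ssec-statement}
Write $L(s,\pi_i)=\sum_n\lambda_i(n)n^{-s}$. Let $N_i$ be the conductor of $\pi_i$ and let $\omega_i$ be its central character, viewed as a Dirichlet character. We fix the following data:
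\begin{enumerate}
\item[(i)] A positive multiple $N$ of $N_1N_2$.
\item[(ii)] An element $r$ of the group $\mathcal R\leq\QQ_{>0}$ generated by the primes dividing $N$.
\item[(iii)] A function $w\in C_c^\infty((1,2))$ and a sign $\kappa=\pm1$.
\end{enumerate}
Let $\sum^\kappa$ denote a sum over primitive characters with $\chi(-1)=\kappa$, and put
\begin{align*}
\langle F(\chi)\rangle&:=\sum_{(q,N)=1}\frac{w(q/Q)}{\varphi(q)}\sumk_{\chi\bmod q}F(\chi),\\
\MM(Q)&:=\Big\langle\chi(r)L(\tfrac12,\pi_1\times\chi)\bar{L(\tfrac12,\pi_2\times\chi)}\Big\rangle.
\end{align*}
For these $\chi$ the functional equation \cite{GJ} reads
\begin{align}\label{fe}
\begin{split}
L(s,\pi_i\times\chi)&=\epsilon_i(\chi)(N_iq^3)^{1/2-s}\gamma_i(s)L(1-s,\pi_i^\vee\times\bar\chi),\\
\epsilon_i(\chi)&=\eta_i\,\omega_i(q)\chi(N_i)g(\chi)^3.
\end{split}
\end{align}
Here $g(\chi):=q^{-1/2}\sum_{x\bmod q}\chi(x)e(x/q)$, and $\gamma_i$ is the quotient of archimedean factors, scaled so that $\gamma_i(\tfrac12)=1$. Both $\gamma_i$ and the constant $\eta_i$ depend only on $\pi_i$ and $\kappa$, and $|\eta_i|=|\gamma_i(\tfrac12+it)|=1$ for real $t$.

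To describe the main term, set
\begin{align*}
\mathfrak s(n)&:=\prod_{p\mid n}(1-p^{-1})\prod_{p\nmid n}(1-p^{-2}-p^{-3}),\\
Z_r(s)&:=\sum_{\substack{m,n\geq1\\ rm=n}}\frac{\mathfrak s(Nm)\lambda_1(m)\bar{\lambda_2(n)}}{(mn)^{s/2}}.
\end{align*}
By Lemma \ref{lem-Z} below, $Z_r$ continues to $\re(s)>\tfrac9{10}$. It is holomorphic there apart from a possible simple pole at $s=1$ when $\pi_1\cong\pi_2$.

\begin{thm}\label{main-thm}
Let $\varepsilon>0$. If $\pi_1\not\cong\pi_2$ then
$$
\MM(Q)=\frac Q2\Big(Z_r(1)+\one_{\omega_1=\omega_2}\,\eta_1\bar{\eta_2}\,\bar{Z_{r'}(1)}\Big)\int w(x)dx+O\left(\frac{Q}{(\log Q)^{1-\varepsilon}}\right),
$$
where $r':=N_2/(rN_1)$. If $\pi_1=\pi_2$ and $r=1$ then
$$
\MM(Q)=\frac Q2\int w(x)\Big(z_{-1}\big(\log(N_1x^3Q^3)-\gamma_1'(\tfrac12)\big)+2z_0\Big)dx+O\left(\frac{Q}{(\log Q)^{1-\varepsilon}}\right),
$$
where $Z_1(1+s)=z_{-1}s^{-1}+z_0+O(s)$ and $z_{-1}>0$.
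\end{thm}

The proof is finished in \S\ref{sec-cross}.

\begin{rems}
(1) No unproved hypothesis is used, and the $\pi_i$ need not be self-dual.

(2) The saving is logarithmic, as in \cite{RY}. We do not obtain a power saving like those of \cite{CKLT}, \cite{CLMR} and \cite{Sh}.

(3) The two terms in the first formula can cancel. The factor $\chi(r)$ lets us prevent this, a device taken from \cite{BFKMMS}.
\end{rems}

\subsection{An application}
In \S\ref{sec-nonv} we deduce the following:

\begin{cor}\label{main-cor}
Let $D\geq1$ be an integer, let $\kappa=\pm1$ and let $\varepsilon>0$. For all large $Q$ there are at least $Q^{1-\varepsilon}$ primitive characters $\chi$ with $\chi(-1)=\kappa$, whose conductor lies in $[Q,2Q]$ and is prime to $D$, such that
$$
L(\tfrac12,\pi_1\times\chi)L(\tfrac12,\pi_2\times\chi)\neq0.
$$
\end{cor}

Thus every isobaric representation of $\GL_6(\A_\QQ)$ of the form $\pi_1\boxplus\pi_2$ has infinitely many twists with nonzero central value. For instance, one may take the adjoint lifts of two non-dihedral newforms. One may also take $\pi_2$ to be a quadratic twist of $\pi_1$. This gives nonvanishing for the base change of $\pi_1$ to a quadratic field, twisted by characters that factor through the norm.

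\subsection{The method}\label{ssec-method}
Let $\Delta$ be slightly larger than any power of $\log Q$. Up to root numbers, each central value is the sum of a Dirichlet polynomial of length $Q^2/\Delta$ and one of length $Q\Delta$. Using the functional equation twice, we write \eqref{prod} as a sum of two kinds of terms.

Terms of the first kind contain no Gauss sum. They lead to a congruence $m\equiv\pm n\pmod q$ with $m,n\leq Q^2/\Delta$. If $m\neq n$ we replace $q$ by the complementary divisor of $m\mp n$, which is smaller. This is the principle behind the $\delta$-symbol of Duke, Friedlander and Iwaniec \cite{DFI} and the asymptotic large sieve \cite{CIS1}. It is applied to cusp forms in \cite{CKLT}, \cite{LLL} and \cite{Sh}. We need a version that loses only powers of $\log Q$.

Terms of the second kind have the shape
\begin{align}\label{cross-intro}
\Big\langle g(\chi)^3\sum_{m,n\leq Q\Delta}\frac{\bar{\lambda_1(m)\lambda_2(n)\chi(mn)}}{\sqrt{mn}}\Big\rangle.
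\end{align}
For these we prove that there is a $\delta_0>0$ such that
\begin{align}\label{ls-intro}
\Big\langle g(\chi)^3\sum_{k\leq K}\sum_{n\leq Q^{\delta_0}}\alpha_k\beta_n\bar\chi(kn)\Big\rangle\ll(K+Q^{2-\delta_0})^{1/2}\|\alpha\|\|\beta\|
\end{align}
for arbitrary sequences $\alpha$ and $\beta$. After Cauchy's inequality and Poisson summation, the nonzero frequencies are long element Kloosterman sums for $\SL_3$, and they cancel when summed over the moduli.

The hardest range in \eqref{cross-intro} is $m\approx n\approx Q$. The point of \eqref{ls-intro} is that the length of $\beta$ does not appear on the right. If $m$ or $n$ has a prime factor between $\Delta^5$ and $Q^{\delta_0}$, we move that prime into $\beta$ and gain a power of $\Delta$. The remaining $m$ and $n$ are so rare that the classical large sieve suffices. Thus we use the factorization of typical integers where earlier work used a factorization of the $L$-function.

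\begin{rem}
The division into ranges is that of \cite{LLL} and \cite{Sh}, and the use of Cauchy's inequality and Poisson summation goes back to \cite{Luo}. Sharma \cite[\S2.4]{Sh} sketches how the case of \eqref{ls-intro} without $\beta$ would follow from an extension of Buttcane's estimate \cite{Bu} allowing denominators and congruence conditions, and leaves that extension open. Proposition \ref{prop-kl} supplies it. The extraction of a prime follows Matom\"aki and Radziwi\l\l{} \cite{MR}. The anatomy of integers is also used to gain logarithms at a critical length in \cite{RY}.
\end{rem}

\subsection{Outline of the paper}
We collect facts about $L$-functions in \S\ref{sec-L}. In \S\ref{sec-first} we write $\MM(Q)=\MM_0(Q)+\MM_1(Q)$ according to the two kinds of terms, and in \S\ref{sec-M0} we evaluate $\MM_0(Q)$. Sums of Kloosterman sums are bounded in \S\ref{sec-kl}, and \eqref{ls-intro} is deduced in \S\ref{sec-ls}. We bound $\MM_1(Q)$ in \S\ref{sec-cross} and prove Corollary \ref{main-cor} in \S\ref{sec-nonv}.

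\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $\tau$ for the divisor function, $\|\cdot\|$ for the $\ell^2$-norm, and $\widetilde F$ for the Mellin transform of $F$. A star restricts a sum to primitive characters or to reduced residues, and $\varphi^*(q)$ is the number of primitive characters modulo $q$. The symbol $L^N$ denotes an $L$-function without its Euler factors at primes dividing $N$. We assume that $Q$ is large and put
$$
\LL:=\log Q,\qquad\Delta:=\exp((\log\LL)^2).
$$
Implied constants may depend on $\varepsilon$, the $\pi_i$ and the data (i)--(iii). The letter $A$ denotes a constant that may change from line to line. It may depend on the same data, except in \S\ref{sec-kl} and \S\ref{sec-ls}, where it is absolute.

\section{Twisted $L$-functions}\label{sec-L}

We use the following known results.
\begin{enumerate}
\item[(a)] For a unitary cuspidal representation of $\GL_n(\A_\QQ)$ with $n\leq3$, the local roots of the standard $L$-function at any prime $p$ have absolute value at most $p^{2/5}$. The real exponents in the Langlands data at infinity have absolute value at most $\tfrac25$. See \cite{LRS}, \cite{MS}.
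\item[(b)] In $\re(s)>\tfrac9{10}$ the function $L^N(s,\pi_i\times\pi_j^\vee)$ is holomorphic, except for a simple pole at $s=1$ that occurs exactly when $\pi_i\cong\pi_j$. It grows polynomially in vertical strips and has no zero on $\re(s)=1$. See \cite{JS}, \cite{MW}, \cite{GS}, \cite{Sha}.
\end{enumerate}

Let $\nu(p)$ be the maximum of $1$ and the absolute values of the local roots of $\pi_1$ and $\pi_2$ at $p$. Extend $\nu$ to a completely multiplicative function, so that $|\lambda_i(n)|\leq\tau(n)^2\nu(n)$. If $p\nmid N$, the three roots of $\pi_i$ are permuted by $z\mapsto1/\bar z$. Hence they are unimodular or of the form $tz,t^{-1}z,z'$ with $t>1$ and $|z|=|z'|=1$. It follows that $\nu(p)\leq1+|\lambda_1(p)|+|\lambda_2(p)|$. By (b) and the Wiener--Ikehara theorem, applied to the logarithmic derivative of $L^N(s,\pi_i\times\pi_i^\vee)$, we get
\begin{align}\label{cheb}
\sum_{p\leq x}\nu(p)^2\log p\ll x.
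\end{align}
Since $\nu(p)^4p^{-2}\leq\nu(p)^2p^{-6/5}$ by (a), this implies, for each fixed $B$, that
\begin{align}\label{nu}
\sum_{p>x}\frac{\nu(p)^4}{p^2}\ll x^{-1/5}\qquad\text{and}\qquad\sum_{n\leq x}\frac{\tau(n)^B\nu(n)^2}{n}\ll(\log2x)^A.
\end{align}

\begin{lem}\label{lem-Z}
The quotient $Z_r(s)/L^N(s,\pi_1\times\pi_2^\vee)$ is an Euler product that converges absolutely and uniformly in $\re(s)\geq\sigma$ for each $\sigma>\tfrac9{10}$. Its factor at $p\nmid N$ does not depend on $r$ or $N$, and equals $1+O(p^{-2/5})$ at $s=1$. If $\pi_1=\pi_2$ and $r=1$, the quotient is positive at $s=1$.
\end{lem}

\begin{proof}
We may assume $\sigma\leq1$. The factors at $p\mid N$ converge by (a). At $p\nmid N$ the factor of $Z_r(s)$ is
$$
1-p^{-2}-p^{-3}+(1-p^{-1})\sum_{j\geq1}\lambda_1(p^j)\bar{\lambda_2(p^j)}p^{-js}.
$$
Dividing by the Rankin--Selberg factor leaves $1+O(\nu(p)^2p^{4/5-2\sigma})$. Now apply \eqref{cheb} and (a). In the last case every factor is positive at $s=1$.
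\end{proof}

Fix integers $\ell_1,\ell_2\in\mathcal R$. Put $a_i(n):=\lambda_i(n/\ell_i)$ if $\ell_i\mid n$, and $a_i(n):=0$ otherwise. For integers $k,s\geq1$ and any Dirichlet character $\psi$ let
$$
D_i(z;k,s,\psi):=\sum_{(n,s)=1}a_i(kn)\psi(n)n^{-z}.
$$

\begin{lem}\label{lem-mv}
This series continues holomorphically to $\re(z)\geq\tfrac12$, with polynomial growth. For $C,T\geq1$ one has
$$
\sum_{c\leq C}\sum_{\psi\bmod c}\int_{-T}^T|D_i(\tfrac12+it;k,s,\psi)|^2dt\ll\tau(ks)^A\nu(k)^2C^2T^2(\log2CT)^A.
$$
\end{lem}

\begin{proof}
Let $\psi$ be induced by the primitive character $\psi^*$ modulo $c/l$. The Euler factors of $D_i$ and of the entire function $L^N(z,\pi_i\times\psi^*)$ agree at $p\nmid Nksl$. Let $\re(z)\geq\tfrac12$, and let $p$ be any other prime, with $p^v\|k$. By (a), the factor of $D_i$ at $p$ is $O((v+1)^2\nu(p)^v)$, and the inverse of the factor of $L^N$ is $O(1)$. This gives the continuation and the bound
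$$
|D_i(z;k,s,\psi)|\ll\tau(ksl)^A\nu(k)|L^N(z,\pi_i\times\psi^*)|.
$$
As $\sum_l\tau(l)^Al^{-2}$ converges, it is enough to prove that
\begin{align}\label{prim-mv}
\sum_{c\leq C}\sums_{\psi\bmod c}\int_{-T}^T|L^N(\tfrac12+it,\pi_i\times\psi)|^2dt\ll C^2T^2(\log2CT)^A.
\end{align}

We use Ramachandra's reflection argument \cite{Ra}. With $z=\tfrac12+it$ and $X=(2CT)^{3/2}$, the value $L^N(z,\pi_i\times\psi)$ equals
$$
\sum_{(n,N)=1}\frac{\lambda_i(n)\psi(n)}{n^z}\exp(-n/X)-\frac1{2\pi i}\int_{(-3/4)}L^N(z+u,\pi_i\times\psi)\Gamma(u)X^udu.
$$
Write the functional equation as
$$
L^N(z+u,\pi_i\times\psi)=\Theta(z+u)L^N(1-z-u,\pi_i^\vee\times\bar\psi).
$$
The conductor of $\pi_i\times\psi$ is $O(c^3)$ by \cite{BH}. By (a) and Stirling's formula, $X^u\Theta(z+u)$ is therefore holomorphic and $O(X^{-\re(u)}(1+|u|)^3)$ for $-\tfrac34\leq\re(u)\leq0$.

Expand the dual series, and move the integral of the terms $n\leq X$ to $\re(u)=-1/(2\log X)$. With the factor $X^{-\re(u)}$ included, each of the three resulting Dirichlet series has coefficients
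$$
b_n\ll|\lambda_i(n)|n^{-1/2}\min(1,(X/n)^{3/4})
$$
that do not depend on $\psi$ or $t$. Gallagher's inequality \cite{Ga} states that
$$
\sum_{c\leq C}\sums_{\psi\bmod c}\int_{-T}^T\Big|\sum_nb_n\psi(n)n^{-it}\Big|^2dt\ll\sum_n(C^2T+n)|b_n|^2.
$$
By \eqref{nu} the right side is $O((C^2T+X)(\log X)^A)$, and \eqref{prim-mv} follows.
\end{proof}

\section{First manipulations with the moment}\label{sec-first}

Fix a smooth $\Phi:(0,\infty)\to[0,1]$ that equals $1$ on $(0,1]$ and $0$ on $[2,\infty)$. Define $\Psi_i$ by
\begin{align}\label{Psi}
\bar{\Psi_i(y)}=-\frac1{2\pi i}\int_{(2)}\gamma_i(\tfrac12-s)\widetilde\Phi(-s)y^{-s}ds.
\end{align}
By (a), the only pole of the integrand in $\re(s)>-\tfrac1{10}$ is at $s=0$. Hence for all $j,B\geq0$
\begin{align}\label{Psi-bd}
(y\partial_y)^j(\Psi_i(y)-1)\ll_jy^{1/20},\qquad(y\partial_y)^j\Psi_i(y)\ll_{j,B}(1+y)^{-B}.
\end{align}
For $Y>0$ put $L_i:=L(\tfrac12,\pi_i\times\chi)$, $\epsilon_i:=\epsilon_i(\chi)$ and
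$$
S_i:=\sum_n\frac{\lambda_i(n)\chi(n)}{\sqrt n}\Phi\Big(\frac nY\Big),\qquad R_i:=\sum_n\frac{\lambda_i(n)\chi(n)}{\sqrt n}\Psi_i\Big(\frac{nY}{N_iq^3}\Big).
$$
Write $S_i$ as a Mellin integral, move the contour to the left and apply \eqref{fe}. This gives the first equality in
\begin{align}\label{afe}
L_i=S_i+\epsilon_i\bar{R_i}=R_i+\epsilon_i\bar{S_i}.
\end{align}
The second follows from $L_i=\epsilon_i\bar{L_i}$.

Multiply out $L_1\bar{L_2}$ using the second expression. In the two mixed terms substitute $R_i=S_i+\epsilon_i(\bar{R_i}-\bar{S_i})$. The result is
$$
L_1\bar{L_2}=R_1\bar{R_2}+\epsilon_1\bar{\epsilon_2}\big(\bar{S_1}R_2+\bar{R_1}S_2-\bar{S_1}S_2\big)+\epsilon_1\bar{S_1S_2}+\bar{\epsilon_2}S_1S_2.
$$
Until \S\ref{sec-nonv} we take
$$
Y:=Q\Delta.
$$
The Gauss sums cancel in $\epsilon_1\bar{\epsilon_2}$. Thus $\MM(Q)=\MM_0(Q)+\MM_1(Q)$, where
\begin{align}
\MM_0(Q)&:=\big\langle\chi(r)R_1\bar{R_2}\big\rangle\label{M0}\\
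&\qquad+\eta_1\bar{\eta_2}\Big\langle\bar{(\omega_2/\omega_1)(q)\chi(r')\big(S_1\bar{R_2}+R_1\bar{S_2}-S_1\bar{S_2}\big)}\Big\rangle,\nonumber\\
\MM_1(Q)&:=\big\langle\chi(r)\big(\epsilon_1\bar{S_1S_2}+\bar{\epsilon_2}S_1S_2\big)\big\rangle.\label{M1}
\end{align}
By linearity we assume from now on that $w$ is real.

\section{Evaluation of $\MM_0(Q)$}\label{sec-M0}

\subsection{The complementary divisor}
Let $a_1,a_2$ be as in Lemma \ref{lem-mv} and let $\xi$ be a Dirichlet character modulo $N$. Let $W$ be a smooth function on $\RR^3$ supported in $[\tfrac12,2]^2\times[1,2]$. Implied constants in this subsection depend linearly on a bound for finitely many derivatives of $W$.

\begin{prop}\label{prop-switch}
Let $M_1,M_2\geq1$ and suppose that $M:=\max(M_1,M_2)\leq Q^3$. Then
\begin{align*}
&\sum_q\frac{\xi(q)}{\varphi(q)}\sumk_{\chi\bmod q}\sum_{m,n}\frac{a_1(m)\bar{a_2(n)}\chi(m)\bar\chi(n)}{\sqrt{mn}}W\Big(\frac m{M_1},\frac n{M_2},\frac qQ\Big)\\
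&=\sum_q\frac{\xi(q)\varphi^*(q)}{2\varphi(q)}\sum_{(n,q)=1}\frac{a_1(n)\bar{a_2(n)}}nW\Big(\frac n{M_1},\frac n{M_2},\frac qQ\Big)+O\Big(Q\LL^A\Big(\frac M{Q^2}\Big)^{\frac1{20}}\Big).
\end{align*}
\end{prop}

\begin{proof}
For $(mn,q)=1$ we have
$$
\sumk_{\chi\bmod q}\chi(m)\bar\chi(n)=\frac12\sum_{ds=q}\mu(s)\varphi(d)\big(\one_{d\mid m-n}+\kappa\one_{d\mid m+n}\big).
$$
The terms with $m-n=0$ in the first indicator give the main term. What remains is $\frac12\sum_{s\leq2Q}\mu(s)(E_s^-+\kappa E_s^+)$, where
$$
E_s^\pm:=\sum_d\frac{\xi(ds)\varphi(d)}{\varphi(ds)}\sum_{\substack{(mn,ds)=1\\ d\mid m\pm n\neq0}}\frac{a_1(m)\bar{a_2(n)}}{\sqrt{mn}}W\Big(\frac m{M_1},\frac n{M_2},\frac{ds}Q\Big).
$$
We claim that
\begin{align}\label{two-bds}
E_s^\pm\ll Q\LL^A\min\big(s^{-3/2},\,s^4M/Q^2\big).
\end{align}
The minimum is at most $s^{-6/5}(M/Q^2)^{1/20}$, so the claim implies the proposition.

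For the first bound, restore the terms with $m\pm n=0$. By \eqref{nu} this costs $O(Q\LL^A/(s\varphi(s)))$. Detect the congruence by characters $\psi$ modulo $d$ and apply Mellin inversion in $m$ and $n$. We obtain integrals of
$$
D_1(\tfrac12+it_1;1,s,\psi)\bar{D_2(\tfrac12+it_2;1,s,\psi)}
$$
against kernels that decay rapidly, uniformly in $d$. Since $\varphi(ds)\gg Q/\LL$, Cauchy's inequality and Lemma \ref{lem-mv} bound the total by $O(Q^{-1}\LL^A\tau(s)^A(Q/s)^2)$. This proves the first bound.

For the second, note that if $d\mid m\pm n$ then $(mn,d)=1$ is equivalent to $(m,d)=1$. We detect this by $\sum_{j\mid(m,d)}\mu(j)$. Fix the sign $\sigma$ of $m\pm n$ and write $\sigma(m\pm n)=db$. We sum over $b$ instead of $d$. Restrict $b$ to a dyadic interval $[B,2B)$. Then $B\ll Ms/Q$, so
$$
T:=1+\frac{Ms}{BQ}\asymp\frac{Ms}{BQ}.
$$
For given $j$ and $b$ we must bound
\begin{align}\label{FG}
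\sum_{m,n}\frac{a_1(m)\bar{a_2(n)}}{\sqrt{mn}}F(m,n)G(m,n),
\end{align}
where, with $d=\sigma(m\pm n)/b$,
\begin{align*}
F(m,n)&:=\one_{j\mid m}\one_{jb\mid m\pm n}\one_{(mn,s)=1}\frac{\xi(ds)}s\prod_{p\mid s,\,p\nmid d}(1-p^{-1})^{-1},\\
G(m,n)&:=W\Big(\frac m{M_1},\frac n{M_2},\frac{\sigma s(m\pm n)}{bQ}\Big).
\end{align*}

We first separate the variables in $F$. This function is bounded by $1$ and periodic modulo $c:=jbNs$. Moreover $F(um,un)=\xi(u)F(m,n)$ for $(u,c)=1$. Split \eqref{FG} according to $k_1=(m,c)$ and $k_2=(n,c)$. On the support of $F$ we have
\begin{align}\label{k-cond}
j\mid k_0:=(k_1,jb)=(k_2,jb),\qquad k_1/k_0\mid Ns,\qquad k_2/k_0\mid Ns.
\end{align}
Put $c_i:=c/k_i$. On $(\ZZ/c_1)^\times\times(\ZZ/c_2)^\times$ expand
$$
F(k_1m',k_2n')=\sum_{\psi_1\bmod c_1}\sum_{\psi_2\bmod c_2}\widehat F(\psi_1,\psi_2)\psi_1(m')\bar{\psi_2}(n').
$$
The coefficient vanishes unless $\psi_1\bar{\psi_2}=\xi$ on $(\ZZ/c)^\times$, so either character determines the other. Given one of $m,n$, at most $Ns$ classes modulo $c$ of the other lie in the support of $F$. Hence
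$$
|\widehat F(\psi_1,\psi_2)|\leq\frac{Ns}{\max(\varphi(c_1),\varphi(c_2))}\ll\frac{s\LL}{\sqrt{c_1c_2}}.
$$

Next we separate the variables in $G$. Its support has measure $O(1/T)$ with respect to $dm\,dn/(mn)$. Each application of $m\partial_m+n\partial_n$ costs $O(1)$, and each application of $m\partial_m$ costs $O(T)$. Therefore $G(m,n)=\iint\widehat G(t_1,t_2)m^{-it_1}n^{it_2}dt_1dt_2$, where, uniformly in $b$,
$$
\widehat G(t_1,t_2)\ll T^{-1}(1+|t_1-t_2|)^{-2}\Big(1+\frac{|t_1|+|t_2|}T\Big)^{-4}.
$$
After a contour shift, the part of \eqref{FG} belonging to $k_1,k_2$ becomes
$$
\sum_{\psi_1,\psi_2}\frac{\widehat F(\psi_1,\psi_2)}{\sqrt{k_1k_2}}\iint\widehat G(t_1,t_2)\frac{k_2^{it_2}}{k_1^{it_1}}D_1(\tfrac12+it_1;k_1,1,\psi_1)\bar{D_2(\tfrac12+it_2;k_2,1,\psi_2)}dt_1dt_2.
$$

Now fix $j,k_1,k_2$ and sum over $b$. Distinct $b$ give distinct $c_i\in[C_i,2C_i)$, where $C_i:=jBNs/k_i\leq BNs$. By Cauchy's inequality and Lemma \ref{lem-mv} the sum is
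$$
\ll\frac{s\LL^A}{T\sqrt{C_1C_2}}\prod_{i=1}^2\frac{\tau(k_i)^A\nu(k_i)C_iT}{\sqrt{k_i}}\ll\frac{s^3M\LL^A}Q\sum_{i=1}^2\frac{\tau(k_i)^A\nu(k_i)^2}{k_i}.
$$
We have $k_i\ll Q^5$. By \eqref{k-cond}, once one of the $k_i$ is given there are at most $\tau(k_i)^2\tau(Ns)$ choices for $j$ and the other. Summing by \eqref{nu}, and then over $B$ and $\sigma$, gives the second bound in \eqref{two-bds}.
\end{proof}

\subsection{The diagonal}

\begin{prop}\label{prop-M0}
In each case of Theorem \ref{main-thm}, $\MM_0(Q)$ equals the stated main term plus $O(Q/\LL)$.
\end{prop}

\begin{proof}
Write $r$ or $r'$ as $\ell_1/\ell_2$, and let $\xi$ be the character modulo $N$ induced by $1$ or $\omega_2/\omega_1$, respectively. Apply smooth dyadic partitions of unity to the four products in \eqref{M0}. By \eqref{Psi-bd}, boxes with $M>Q^3$ are negligible. On the other boxes the weight and its derivatives are $O((1+M\Delta/Q^2)^{-1})$. Thus Proposition \ref{prop-switch} replaces each product by its diagonal, with total error $O(Q\LL^A\Delta^{-1/20})$.

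For smooth $f$ supported in $[1,2]$ we have
$$
\sum_{(q,n)=1}\frac{\xi(q)\varphi^*(q)}{\varphi(q)}f\Big(\frac qQ\Big)=\one_{\xi\text{ principal}}\,\mathfrak s(Nn)Q\int f(x)dx+O(\tau(n)Q^{1/2}\|f\|_{C^1}).
$$
Indeed, the coefficients on the left have the form $\xi*h$ with $\sum_k|h(k)|k^{-1/2}\ll\tau(n)$, and
$$
(1-p^{-1})\sum_{j\geq0}\frac{\varphi^*(p^j)}{\varphi(p^j)p^j}=1-p^{-2}-p^{-3}.
$$
On the diagonals of the products containing an $S_i$ we may replace $\Psi_1$ and $\Psi_2$ by $1$, since their arguments are $O(\Delta^2/Q)$. By \eqref{nu} and \eqref{Psi-bd}, both steps introduce errors that save a power of $Q$.

Each of the two brackets in \eqref{M0} has now been reduced, up to conjugation and the factor $\one_{\xi\text{ principal}}$, to
\begin{align}\label{diag}
\frac Q2\int w(x)\sum_{rm=n}\frac{\mathfrak s(Nm)\lambda_1(m)\bar{\lambda_2(n)}}{\sqrt{mn}}F\Big(\frac{\sqrt{mn}}X\Big)dx.
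\end{align}
For the first bracket, $X=N_1x^3Q^3/Y$ and $F$ is a product of fixed dilates of $\Psi_1$ and $\bar{\Psi_2}$. For the second, $r$ is replaced by $r'$, $X=Y$, and $1-F$ is a product of two fixed dilates of $1-\Phi$. In both cases $\widetilde F$ is holomorphic in $\re(s)>-\frac1{20}$ away from $0$, and $\widetilde F(s)=s^{-1}+c(F)+O(s)$ with
$$
c(F):=\int_0^\infty(F(y)-\one_{y\leq1})\frac{dy}y.
$$
By Lemma \ref{lem-Z} and (b), the inner sum in \eqref{diag} is
$$
\mathrm{Res}_{s=0}\,Z_r(1+s)X^s\widetilde F(s)+O(X^{-1/30}).
$$
If $\pi_1\not\cong\pi_2$ the residue is $Z_r(1)$, and we are done.

If $\pi_1=\pi_2$ and $r=1$, the residue is $z_{-1}(\log X+c(F))+z_0$. The two values of $X$ have product $N_1x^3Q^3$. It remains to check that
$$
c(|\Psi_1|^2)+c(1-(1-\Phi)^2)=-\gamma_1'(\tfrac12).
$$
Let $\Psi_0(y):=1-\Phi(1/y)$, so that $\widetilde\Psi_0(s)=-\widetilde\Phi(-s)$. The left side is $\int_0^\infty(|\Psi_1|^2-\Psi_0^2)\frac{dy}y$. By \eqref{Psi} and Plancherel's formula it equals
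$$
\lim_{\sigma\to0^+}\frac1{2\pi}\int_\RR\frac{|\gamma_1(\tfrac12-\sigma-it)|^2-1}\sigma\cdot\sigma|\widetilde\Phi(-\sigma-it)|^2dt.
$$
Since $|\gamma_1|=1$ on the critical line, $\gamma_1'(\tfrac12)$ is real. For the same reason the first factor extends continuously to $\sigma=0$, grows at most polynomially in $t$, and equals $-2\gamma_1'(\tfrac12)$ at $\sigma=t=0$. The second factor decays rapidly and tends to $\pi$ times the point mass at $t=0$. The limit is thus $-\gamma_1'(\tfrac12)$.
\end{proof}

\section{Bounds for sums of Kloosterman sums}\label{sec-kl}

For $y\in\QQ^\times$ with numerator and denominator prime to $c$, let
$$
\Kl(y;c):=\sum_{\substack{x_1,x_2\bmod c\\ x_1x_2\equiv y}}e\Big(\frac{x_1+x_2}c\Big).
$$
The goal of this section is the following power saving over Weil's bound:

\begin{prop}\label{prop-kl}
There are absolute constants $A,\delta>0$ with the following property. Let $L\geq1$ be an integer, let $v_1,v_2\in\QQ^\times$ have numerators and denominators dividing $L$, and let $F:(\ZZ/L)^2\to\CC$ satisfy $|F|\leq1$. Let $X\geq1$, let $X_1,X_2\in[X/L,X]$, and let $W$ be smooth and supported in $[1,2]^2$. Then
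$$
\sum_{\substack{(c_1,c_2)=1\\ (c_1c_2,L)=1}}F(c_1,c_2)\Kl(v_1c_2;c_1)\Kl(v_2c_1;c_2)W\Big(\frac{c_1}{X_1},\frac{c_2}{X_2}\Big)\ll L^AX^{3-\delta}.
$$
The implied constant depends only on bounds for finitely many derivatives of $W$.
\end{prop}

Let $G=\SL_3(\RR)$, let $U$ be the group of upper triangular unipotent matrices, and put
$$
\psi(u):=e(u_{12}+u_{23}),\qquad\psi'(u):=e(v_1u_{12}+v_2u_{23}).
$$

\subsection{Matrix coefficients}
On a unitary representation of $G$, let $\mathcal S$ be the Sobolev norm defined by a fixed sufficiently large power of the Casimir operator of $\SO(3)$.

\begin{lem}\label{lem-mc}
Let $\Gamma\leq\SL_3(\ZZ)$ be a principal congruence subgroup such that $\psi'$ is trivial on $\Gamma\cap U$. Let $f'\in C^\infty(G)$ satisfy $f'(ug)=\psi'(u)f'(g)$ and have compact support modulo $U(\RR)$. Put $P'(g):=\sum_{\gamma\in(\Gamma\cap U)\backslash\Gamma}f'(\gamma g)$. If $P\in C_c^\infty(\Gamma\backslash G)$ and $a=\mathrm{diag}(a_1,a_2,a_3)\in G$ with $0<a_1\leq a_2\leq a_3$, then
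$$
\int_{\Gamma\backslash G}P(ga)\bar{P'(g)}dg\ll(a_1/a_3)^{11/20}\mathcal S(P)\mathcal S(P'),
$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Embed $L^2(\Gamma\backslash G)$ in $L^2(\RR_{>0}\GL_3(\QQ)\backslash\GL_3(\A_\QQ))$. By Langlands' spectral decomposition and \cite{MW}, the latter is the sum of two invariant subspaces. The first is a direct integral of representations induced from unitary cuspidal representations of Levi subgroups, including $\GL_3$ itself. The second is built from one-dimensional representations and from Eisenstein series induced from one-dimensional representations of $\GL_2\times\GL_1$. These have no nondegenerate Whittaker coefficients. Unfolding therefore shows that $P'$ lies in the first subspace.

By Cauchy's inequality it suffices to prove the stated bound for smooth vectors in the archimedean component $\Pi$ of each representation in the first subspace. Such a $\Pi$ is unitary and generic. By \cite{Vo} and (a) of \S\ref{sec-L}, either $\Pi$ is tempered, or it is induced from a representation $\sigma$ of $\GL_2(\RR)\times\GL_1(\RR)$ that is a unitary twist of a complementary series $\sigma_s$ with $0<s\leq\tfrac25$.

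For $\theta\geq0$ let $\Xi_\theta$ be the spherical function of $G$ with parameter $(\theta,0,-\theta)$. Let $\Xi'_\theta$ be that of $\GL_2(\RR)$ with parameter $(\theta,-\theta)$. By \cite[Proposition 7.15]{Kn},
\begin{align}\label{sph}
\Xi_\theta(a)\ll_\varepsilon(a_1/a_3)^{1-\theta-\varepsilon}.
\end{align}
In a tempered representation, the matrix coefficient of smooth vectors $\phi,\phi'$ is $O(\Xi_0\,\mathcal S(\phi)\mathcal S(\phi'))$ by \cite{CHH}. This settles the first case.

In the second case $\sigma_s\otimes\sigma_{1/10}$ is a tempered representation of $\SL_2(\RR)$. Apply \cite{CHH} to it, with the spherical vector in the second factor. It follows that the matrix coefficients of $\sigma$ are $O(\Xi'_0/\Xi'_{1/10})=O(\Xi'_\theta)$ times $\SO(2)$-Sobolev norms, where $\theta=0.42$. This bound is uniform in $s$.

We pass to $\Pi$ by Herz's majorization. Realize $\Pi$ on $\sigma$-valued functions on $\SO(3)$. By the Sobolev embedding theorem, the $\SO(2)$-Sobolev norm of every value $\phi(k)$ is $O(\mathcal S(\phi))$. Let $m(g)$ be the Levi component in the Iwasawa decomposition of $g$ for the inducing parabolic, and let $\delta_{2,1}$ be its modulus character. Then
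\begin{align*}
(\Pi(a)\phi,\phi')&=\int_{\SO(3)}(\phi(ka),\phi'(k))dk\\
&\ll\mathcal S(\phi)\mathcal S(\phi')\int_{\SO(3)}\delta_{2,1}^{1/2}(m(ka))\,\Xi'_\theta(m(ka))dk.
\end{align*}
The last integral is $\Xi_\theta(a)$, by induction in stages. Now use \eqref{sph}.
\end{proof}

\subsection{Kloosterman sums for the long element}
For $g\in G$ put $c_1(g):=g_{31}$ and $c_2(g):=g_{21}g_{32}-g_{22}g_{31}$. These functions are invariant under $U$ on both sides. On the open cell $c_1c_2\neq0$ there is a unique factorization
\begin{align}\label{bruhat}
g=u\,n(c_1,c_2)\,u',\qquad n(c_1,c_2):=\begin{pmatrix}&&1/c_2\\&-c_2/c_1&\\c_1&&\end{pmatrix},
\end{align}
with $u,u'\in U$. One computes that
\begin{align}\label{entries}
\begin{split}
c_1u_{23}&=g_{21},\qquad c_2u_{12}=g_{11}g_{32}-g_{12}g_{31},\\
c_1u'_{12}&=g_{32},\qquad c_2u'_{23}=g_{21}g_{33}-g_{23}g_{31}.
\end{split}
\end{align}

Let $c_1,c_2\geq1$ be prime to $L$, and choose integers $v_i^*\equiv v_i\pmod{c_1c_2}$. The long element Kloosterman sum is
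$$
\mathcal K(c_1,c_2):=\sum_\gamma e(u_{12}+u_{23}+v_1^*u'_{12}+v_2^*u'_{23}),
$$
where $\gamma=u\,n(c_1,c_2)u'$ runs over the classes in $U(\ZZ)\backslash\SL_3(\ZZ)/U(\ZZ)$ with the given $c_1,c_2$. We need two known facts. By \cite[\S4]{BFG},
\begin{align}\label{K-fact}
\mathcal K(c_1,c_2)=\Kl(v_1c_2;c_1)\Kl(v_2c_1;c_2)\qquad\text{if }(c_1,c_2)=1.
\end{align}
Since the indices are prime to $c_1c_2$, Stevens' bound \cite[Theorem 5.1]{St}, in the uniform form stated in \cite[\S4]{BBM}, gives
\begin{align}\label{stevens}
\mathcal K(c_1,c_2)\ll_\varepsilon(c_1c_2)^{1/2+\varepsilon}\gcd(c_1,c_2)^{1/2}.
\end{align}

We now express $\mathcal K$ in terms of the character $\psi'$, which does not depend on $c_1,c_2$. Let $\mathcal A$ be the set of $\gamma\in\SL_3(\ZZ)$ that are antidiagonal modulo $L$. The factorization \eqref{bruhat} exists and is unique over $\ZZ/L$ when $c_1c_2$ is a unit. Hence each double coset in $\mathcal K(c_1,c_2)$ meets $\mathcal A$ in exactly one double coset of $U(L\ZZ)$. For $\gamma\in\mathcal A$ the four integers in \eqref{entries} are divisible by $L$, so $v_i^*$ may be replaced by $v_i$. Thus
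\begin{align}\label{K-level}
\mathcal K(c_1,c_2)=\sum_{\substack{\gamma\in U(L\ZZ)\backslash\mathcal A/U(L\ZZ)\\ \gamma=u\,n(c_1,c_2)u'}}\psi(u)\psi'(u').
\end{align}

\begin{proof}[Proof of Proposition \ref{prop-kl}]
By Weil's bound we may assume that $X$ is large and $L^4\leq X$. For $d\geq1$ put
$$
\Sigma_d:=\sum_{\substack{d\mid c_1,\ d\mid c_2\\ (c_1c_2,L)=1}}F(c_1,c_2)\mathcal K(c_1,c_2)W\Big(\frac{c_1}{X_1},\frac{c_2}{X_2}\Big).
$$
By \eqref{K-fact} the sum in the proposition is $\sum_d\mu(d)\Sigma_d$. By \eqref{stevens} the terms with $d>D$ contribute $O(X^{3+\varepsilon}D^{-1/2})$. We take $D$ to be a small power of $X$. It then suffices to find an absolute $\delta'>0$ such that
\begin{align}\label{Sd}
\Sigma_d\ll(Ld)^AX^{3-\delta'}.
\end{align}

Let $\Gamma$ be the principal congruence subgroup of level $Ld$. For $\gamma\in\SL_3(\ZZ)$ let $\Omega(\gamma):=F(c_1(\gamma),c_2(\gamma))$ if $\gamma\in\mathcal A$ and $d$ divides both $c_i(\gamma)$, and let $\Omega(\gamma):=0$ otherwise. This function is invariant on both sides under $\Gamma$ and under $U(L\ZZ)$. Fix $\phi\in C_c^\infty(U(\RR))$ of integral $1$. Define $f\in C^\infty(G)$ by
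$$
f(u\,n(t_1,t_2)u'):=\psi(u)W(t_1,t_2)\phi(u')
$$
on the open cell and by $0$ elsewhere, and set
$$
P(g):=\sum_{\gamma\in U(L\ZZ)\backslash\SL_3(\ZZ)}\Omega(\gamma)f(\gamma g).
$$
Then $P\in C_c^\infty(\Gamma\backslash G)$, and $P$ is left invariant under $U(L\ZZ)$. The support of $f$ lies in $U(\ZZ)C$ for a fixed compact set $C$, so at each point the sum has $O(L^3)$ nonzero terms. As $\Gamma\backslash G$ has volume $O((Ld)^8)$, we get $\mathcal S(P)\ll(Ld)^A$.

Let $a:=\mathrm{diag}(X_1^{-1},X_1X_2^{-1},X_2)$. Then $a_1/a_2$ and $a_2/a_3$ are at most $L^2/X$, and $n(c_1,c_2)a=n(c_1/X_1,c_2/X_2)$. Let $\rho>0$ be small, and let $b\in G$ be lower triangular with entries within $\rho$ of those of the identity. Then $b':=a^{-1}ba$ has the same property. Consider
$$
I(b):=\int_{U(L\ZZ)\backslash U(\RR)}P(uba)\bar{\psi'(u)}du.
$$
The function $g\mapsto f(gb')$ is supported, modulo $U(\RR)$, in a fixed compact subset of the open cell. Hence only $\gamma$ in the open cell contribute to $I(b)$. Unfold using \eqref{K-level} and substitute $u\mapsto aua^{-1}$. This gives
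$$
(X_1X_2)^2I(b)=\sum_{c_1,c_2}F(c_1,c_2)\mathcal K(c_1,c_2)\int_{U(\RR)}f\Big(n\Big(\frac{c_1}{X_1},\frac{c_2}{X_2}\Big)ub'\Big)\bar{\psi'(aua^{-1})}du,
$$
with $c_1,c_2$ restricted as in $\Sigma_d$. The integrand vanishes unless $c_i\asymp X_i$ and $u$ is bounded. In that case $\psi'(aua^{-1})=1+O(L^3/X)$, so the integral is $W(c_1/X_1,c_2/X_2)+O(\rho+X^{-1/4})$. By \eqref{stevens},
\begin{align}\label{Ib}
(X_1X_2)^2I(b)=\Sigma_d+O\big((\rho+X^{-1/4})X^{3+\varepsilon}\big).
\end{align}

We now thicken the unipotent orbit, in the manner of Margulis. In the coordinates $g=ub$, Haar measure on $G$ is $du\,db$, where $db$ is a right Haar measure on the lower triangular group. Let $\phi_\rho\geq0$ be a bump function of integral $1$ supported on the $b$ considered above. Put $f'(ub):=\psi'(u)\phi_\rho(b)$, extended by zero, and form $P'$ as in Lemma \ref{lem-mc}. Then $\mathcal S(P')\ll(Ld/\rho)^A$, and unfolding gives
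$$
\int_{\Gamma\backslash G}P(ga)\bar{P'(g)}dg=d^3\int I(b)\phi_\rho(b)db.
$$
Since $a_1/a_3=(X_1X_2)^{-1}$, Lemma \ref{lem-mc} and \eqref{Ib} yield
$$
\Sigma_d\ll(Ld/\rho)^AX^{29/10}+(\rho+X^{-1/4})X^{3+\varepsilon}.
$$
Taking $\rho^{-1}$ to be a small power of $X$ proves \eqref{Sd}.
\end{proof}

\section{A large sieve inequality for cubes of Gauss sums}\label{sec-ls}

We can now prove the inequality announced in \S\ref{ssec-method}:

\begin{prop}\label{prop-ls}
There is an absolute constant $\delta_0\in(0,1)$ such that, for every Dirichlet character $\xi$ modulo $N$, every fixed $r\in\mathcal R$, every $K\geq1$ and all complex $\alpha_k,\beta_n$,
$$
\Big\langle\xi(q)\chi(r)g(\chi)^3\sum_{k\leq K}\sum_{n\leq Q^{\delta_0}}\alpha_k\beta_n\bar\chi(kn)\Big\rangle\ll(K+Q^{2-\delta_0})^{1/2}\|\alpha\|\|\beta\|.
$$
\end{prop}

We first record a local computation (compare \cite[\S3]{LLL}). For $y$ prime to $q$ let
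$$
\Kl^*(y;q):=\frac q{\varphi(q)}\sums_{\chi\bmod q}g(\chi)^2\bar\chi(y).
$$

\begin{lem}\label{lem-prim}
If $(q_0,q_1)=1$ then
$$
\Kl^*(y;q_0q_1)=\Kl^*(yq_1^{-2};q_0)\sum_{\substack{lc=q_1\\ (l,c)=1}}\frac{\mu(l)}{\varphi(l)}\Kl(y(q_0l)^{-2};c).
$$
In particular $\Kl^*(y;q)$ is real and $O(q^{1/2+\varepsilon})$.
\end{lem}

\begin{proof}
If all characters are included in the sum defining $\Kl^*$, one gets $\Kl$. Imprimitive characters modulo $p^j$ have Gauss sum $0$ when $j\geq2$. So $\Kl^*(y;p^j)=\Kl(y;p^j)$ for $j\geq2$, while $\Kl^*(y;p)=\Kl(y;p)-1/(p-1)$. By the Chinese remainder theorem,
$$
\Kl^*(y;q_0q_1)=\Kl^*(yq_1^{-2};q_0)\Kl^*(yq_0^{-2};q_1),
$$
and likewise for $\Kl$. Factor $q_1$ into prime powers and expand. The last assertion follows from the case $q_0=1$ and Weil's bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ls}]
Put $H:=Q^{\delta_0}$. Extending $\alpha$ by zero, we may assume that $K\geq Q^2/H$. We remove the parity condition by allowing $r=\pm\ell_1/\ell_2$. For primitive $\chi$ and every integer $k$ one has
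$$
g(\chi)\bar\chi(k)=q^{-1/2}\sums_{x\bmod q}\chi(x)e(kx/q).
$$
So the sum to be bounded is $\sum_k\alpha_k\sum_q\sum^*_{x\bmod q}G(x,q)e(kx/q)$, where
\begin{align*}
G(x,q)&:=\frac{\xi(q)w(q/Q)}{q^{1/2}\varphi(q)}\sums_{\chi\bmod q}g(\chi)^2\chi(rx)\sum_n\beta_n\bar\chi(n)\\
&=\frac{\xi(q)w(q/Q)}{q^{3/2}}\sum_{(n,q)=1}\beta_n\Kl^*\Big(\frac n{rx};q\Big).
\end{align*}

Choose an even Schwartz function $V\geq0$ such that $V\geq1$ on $[0,1]$ and $\widehat V$ is supported in $[-\tfrac14,\tfrac14]$. Apply Cauchy's inequality in $k$, insert $V(k/K)$ and use Poisson summation. The square of the absolute value of our sum is then at most $\|\alpha\|^2$ times
\begin{align}\label{poisson}
K\sum_{|h|\leq Q^2/K}\sum_{q,q'}\widehat V\Big(\frac{Kh}{qq'}\Big)\sums_{\substack{x\bmod q,\ x'\bmod q'\\ xq'-x'q\equiv h\ (qq')}}G(x,q)\bar{G(x',q')}.
\end{align}
If $h=0$ then $q=q'$ and $x=x'$. Since $H<q$, two applications of orthogonality give $\sum^*_x|G(x,q)|^2\ll\|\beta\|^2/q$. So $h=0$ contributes $O(K\|\beta\|^2)$.

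The other terms of \eqref{poisson} contribute $O(Q^{-1}H\|\beta\|^2\max|J|)$. Here the maximum is over $0<|h|\leq Q^2/K\leq H$ and $n,n'\leq H$, and
$$
J:=\sum_{\substack{(q,n)=1\\ (q',n')=1}}\xi(q)\bar\xi(q')W\Big(\frac qQ,\frac{q'}Q\Big)\sums_{\substack{x\bmod q,\ x'\bmod q'\\ xq'-x'q\equiv h\ (qq')}}\Kl^*\Big(\frac n{rx};q\Big)\Kl^*\Big(\frac{n'}{rx'};q'\Big).
$$
The weight $W(y,y'):=w(y)w(y')(yy')^{-3/2}\widehat V(Kh/(Q^2yy'))$ has bounded derivatives. It therefore suffices to prove that
\begin{align}\label{J}
J\ll Q^3H^{-2}.
\end{align}

The congruence in $J$ has no solution unless $(q,q')\mid h$, and it has at most $(q,q')\leq H$ solutions. Put $E:=|h|nn'N$. Let $q_0$ and $q_0'$ be the largest divisors of $q$ and $q'$ composed of primes dividing $E$. Apply Lemma \ref{lem-prim} to both factors, and write
$$
q=mc_1,\quad m=q_0l,\qquad q'=m'c_2,\quad m'=q_0'l'.
$$
By Weil's bound, the terms with $m>H^7$ contribute
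$$
\ll HQ^{3+\varepsilon}\sum_{\substack{q_0\mid E^\infty,\ l\geq1\\ q_0l>H^7}}\frac1{q_0l\varphi(l)}\ll H^{-5/2}Q^{3+2\varepsilon}.
$$
This is acceptable for \eqref{J}, and the same holds for the terms with $m'>H^7$.

Now fix $q_0,l,q_0',l'$ with $m,m'\leq H^7$, and put $L:=\ell_1\ell_2E(mm')^2\ll H^A$. Because $(q,q')\mid h$, the remaining sum runs over $c_1,c_2$ with $(c_1,c_2)=(c_1c_2,L)=1$. The congruence splits into the three conditions
\begin{gather*}
xm'c_2\equiv h\pmod{c_1},\qquad-x'mc_1\equiv h\pmod{c_2},\\
xm'c_2-x'mc_1\equiv h\pmod{mm'}.
\end{gather*}
The first two determine $x$ modulo $c_1$ and $x'$ modulo $c_2$. The Kloosterman sums to these moduli become
$$
\Kl(v_1c_2;c_1)\Kl(v_2c_1;c_2),\qquad v_1:=\frac{nm'}{rhm^2},\quad v_2:=-\frac{n'm}{rhm'^2}.
$$
The third condition involves only $x$ modulo $m$ and $x'$ modulo $m'$. Sum the product of the two factors $\Kl^*$ of moduli $q_0,q_0'$ over its solutions in reduced residues, and multiply by $\xi(q)\bar\xi(q')$. The result is a function of $(c_1,c_2)$ modulo $L$ of size $O(L)$.

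Thus Proposition \ref{prop-kl} applies with $X=Q$, $X_1=Q/m$ and $X_2=Q/m'$. After summing over $q_0,l,q_0',l'$, these terms contribute $O(H^AQ^{3-\delta})$. This proves \eqref{J} when $\delta_0$ is small enough.
\end{proof}

\section{The terms containing Gauss sums}\label{sec-cross}

Together with Proposition \ref{prop-M0}, the following result proves Theorem \ref{main-thm}:

\begin{thm}\label{thm-cross}
One has $\MM_1(Q)\ll Q(\log\LL)^A/\LL$.
\end{thm}

\begin{proof}
For a character $\xi$ modulo $N$, an element $r_0\in\mathcal R$ and sequences $b,b'$ supported in $[1,2Y]$, put
$$
\mathcal C(b,b'):=\Big\langle\xi(q)\chi(r_0)g(\chi)^3\sum_{m,n}b(m)b'(n)\bar\chi(mn)\Big\rangle.
$$
This form is symmetric and bilinear. By \eqref{fe} and \eqref{M1} it suffices to bound $\mathcal C(b_1,b_2)$ for $r_0\in\{rN_1,N_2/r\}$, where
$$
b_i(n):=\bar{\lambda_i(n)}n^{-1/2}\Phi(n/Y).
$$
Cauchy's inequality and the classical large sieve give
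\begin{align}\label{classical}
\mathcal C(b,b')\ll Q(\log\LL)\|b\|\|b'\|.
\end{align}

Call a sequence \emph{tame} if it is $O(\tau(n)^A\nu(n)n^{-1/2})$. The Dirichlet convolution of two tame sequences is tame. By \eqref{nu}, a tame sequence supported in $[1,Q^3]$ has norm $O(\LL^A)$.

Let $\mathcal P$ be the set of primes in $(\Delta^5,Q^{\delta_0}]$, and let $\omega_{\mathcal P}(n)$ be the number of them dividing $n$. Put $\Theta(y):=\Phi(y/Y)-\Phi(y\Delta^2/Q)$. This function is supported in $[Q\Delta^{-2},2Q\Delta]$. Write $b_i=b_i^{\mathrm{short}}+b_i^{\mathrm{typ}}+b_i^{\mathrm{rare}}$, where the three pieces are obtained by replacing $\Phi(n/Y)$ with
$$
\Phi(n\Delta^2/Q),\qquad\Theta(n)\one_{\omega_{\mathcal P}(n)\geq1},\qquad\Theta(n)\one_{\omega_{\mathcal P}(n)=0},
$$
respectively. We claim that for every tame $b$ supported in $[1,2Y]$,
\begin{align}\label{claim}
|\mathcal C(b_i^{\mathrm{short}},b)|+|\mathcal C(b_i^{\mathrm{typ}},b)|\ll Q\LL^A\Delta^{-1/2}.
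\end{align}

For the first term apply Proposition \ref{prop-ls} with $\alpha=b_i^{\mathrm{short}}*b$, with $K=4Q^2/\Delta$, and with $\beta$ the indicator of $n=1$.

For the second we use Ramar\'e's identity, as in \cite{MR}. The sequence
$$
b_i^\sharp(n):=\frac{\Theta(n)}{\sqrt n}\sum_{\substack{pm=n\\ p\in\mathcal P}}\frac{\bar{\lambda_i(p)\lambda_i(m)}}{1+\omega_{\mathcal P}(m)}
$$
is tame. It agrees with $b_i^{\mathrm{typ}}(n)$ unless $p^2\mid n$ for some $p\in\mathcal P$. Hence, by \eqref{nu},
$$
\|b_i^{\mathrm{typ}}-b_i^\sharp\|^2\ll\LL^A\sum_{p>\Delta^5}\frac{\nu(p)^4}{p^2}\ll\LL^A\Delta^{-1}.
$$
By \eqref{classical} we may therefore replace $b_i^{\mathrm{typ}}$ by $b_i^\sharp$.

Split $\mathcal P$ into $O(\LL)$ ranges $P<p\leq2P$ with $P\geq\Delta^5$. In each range the support of $\Theta$ allows us to impose $m\leq2Y/P$. Having done so, separate $p$ from $m$ by writing
$$
\Theta(pm)=\frac1{2\pi}\int_\RR\widetilde\Theta(it)(pm)^{-it}dt,\qquad\int_\RR|\widetilde\Theta(it)|dt\ll\LL.
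$$
For each $t$ apply Proposition \ref{prop-ls}. We take $\beta_p=\bar{\lambda_i(p)}p^{-1/2-it}$ on the primes of the range, and we take $\alpha$ to be the convolution of $b$ with the sequence in $m$. Both are tame, and we may take $K=4Y^2/P\leq4Q^2\Delta^{-3}$. This proves \eqref{claim}.

By \eqref{classical} and \eqref{claim} it remains to show that
\begin{align}\label{rare}
\|b_i^{\mathrm{rare}}\|^2\ll(\log\LL)^A/\LL.
\end{align}
Let $f(n):=|\lambda_i(n)|^2\one_{\omega_{\mathcal P}(n)=0}$. This is a nonnegative multiplicative function. By \eqref{cheb} and (a) of \S\ref{sec-L} we have, uniformly in $Q$,
$$
\sum_{p\leq y}f(p)\log p\ll y,\qquad\sum_p\sum_{j\geq2}\frac{f(p^j)\log p^j}{p^j}\ll1.
$$
Under these hypotheses \cite[Theorem 01]{HT} gives the first inequality in
$$
\sum_{n\leq x}f(n)\ll\frac x{\log x}\sum_{n\leq x}\frac{f(n)}n\ll\frac x{\log x}\exp\Big(\sum_{p\leq x,\ p\notin\mathcal P}\frac{\nu(p)^2}p\Big).
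$$
For $x\leq Q^2$ the last sum over primes is $O(\log\log\Delta)$, by \eqref{cheb}. The support of $\Theta$ is covered by $O(\log\Delta)$ dyadic intervals, and $\log\Delta=(\log\LL)^2$. This proves \eqref{rare}.
\end{proof}

\section{Simultaneous nonvanishing}\label{sec-nonv}

We first check that the main term can be made nonzero.

\begin{lem}\label{lem-nonzero}
Suppose that $\pi_1\not\cong\pi_2$. There are a multiple $N$ of $DN_1N_2$ and an $r\in\mathcal R$ such that
$$
Z_r(1)+\eta\,\bar{Z_{r'}(1)}\neq0,\qquad\text{where }\eta:=\one_{\omega_1=\omega_2}\,\eta_1\bar{\eta_2}.
$$
\end{lem}

\begin{proof}
By strong multiplicity one \cite{JS} there is a prime $p_0\nmid N_1N_2$ at which the Euler factors of $\pi_1$ and $\pi_2$ differ. Let $N$ be divisible by $p_0DN_1N_2$ and by all primes up to a large bound. Let $\mathbb T$ be the compact dual group of $\mathcal R$. For $t\in\mathbb T$ put
$$
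E_i(t):=\sum_{n\mid N^\infty}\lambda_i(n)t(n)n^{-1/2}.
$$
By (a) of \S\ref{sec-L}, this is a holomorphic and nowhere vanishing function of the variables $t(p)$ on the closed unit polydisc. By Lemma \ref{lem-Z} and (b) of \S\ref{sec-L}, there is a constant $C\neq0$, independent of $r$, such that
$$
Z_r(1)=C\int_{\mathbb T}t(r)E_1(t)\bar{E_2(t)}dt.
$$

Suppose the expression in the lemma vanishes for every $r$. Then all Fourier coefficients of
$$
CE_1(t)\bar{E_2(t)}+\eta\,\bar C\,t(N_1/N_2)\bar{E_1(t)}E_2(t)
$$
vanish, so this function is zero. Fix $t(p)$ for $p\neq p_0$. On the circle $|t(p_0)|=1$ the quotient $E_1/E_2$ is then a constant multiple of its complex conjugate. Since it is holomorphic in the disc, it is constant. Both Euler factors at $p_0$ have constant term $1$, so they are equal. This contradicts the choice of $p_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
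Take $w\geq0$ and nonzero. If $\pi_1\cong\pi_2$ let $N=DN_1N_2$ and $r=1$. Otherwise choose $N$ and $r$ by Lemma \ref{lem-nonzero}. In either case Theorem \ref{main-thm} gives $|\MM(Q)|\gg Q$. Therefore
$$
\sum_\chi|L_1L_2|\gg Q^2/\LL,
$$
where $\chi$ runs over the primitive characters of parity $\kappa$ whose conductor lies in $[Q,2Q]$ and is prime to $N$.

Now use \eqref{afe} with $Y=Q^{3/2}$. Truncate $R_i$ at $n\leq Q^{3/2+\varepsilon}$, and separate $n$ from $q$ by moving the contour in \eqref{Psi} to $\re(s)=\varepsilon$. Apply the classical large sieve to the squares of the resulting polynomials. With \eqref{nu} this gives
$$
\sum_\chi|L_i|^4\ll Q^{3+O(\varepsilon)}.
$$
By H\"older's inequality, the number of $\chi$ with $L_1L_2\neq0$ is $\gg Q^{1-O(\varepsilon)}$. Since $\varepsilon$ is arbitrary, the corollary follows.
\end{proof}

\end{document}
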